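\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\NAE}{\mathbf{NAE}}
\newcommand{\CF}{\mathbf{CF}}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}

\begin{document}

\title{Hardness of nonmonochromatic and conflict-free hypergraph colourings\\ with superpolylogarithmically many colours}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

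\begin{abstract}
We show that approximate colouring of $N$-vertex hypergraphs stays hard when the number of available colours exceeds every power of $\log N$.

Firstly, we prove that it is \NP-hard to colour a 2-colourable $r$-uniform hypergraph with $2^{(\log N)^\gamma}$ colours, for all constant $r\geq 6$ and $\gamma<\max\{1/5,1-6/r\}$. The exponent thus tends to~1 with the uniformity. Earlier \NP-hardness results reached only polylogarithmically many colours.

Secondly, we prove that colouring a $k$-colourable $r$-uniform hypergraph with $2^{(\log N)^\gamma}$ colours is quasi-\NP-hard for all constant $\gamma<1/8$, $k\geq2$ and $r\geq3$, with the single exception of $(k,r)=(2,3)$.

Thirdly, we obtain corresponding results for conflict-free colourings.
\end{abstract}

\section{Introduction}

\paragraph{Hypergraph colouring}
Suppose that a hypergraph on $N$ vertices can be coloured with $k$ colours so that no edge is monochromatic. How many colours does an efficient algorithm need? The known algorithms use $N^{\Omega(1)}$ colours, already for 2-colourable 3-uniform hypergraphs~\cite{KNS01}. On the other hand, achieving any constant number of colours is \NP-hard~\cite{GHS02,DRS05}, and recent preprints establish this for 3-colourable graphs as well~\cite{FMW26,OAI26}. This paper is about the range in between.

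\paragraph{Promise CSPs}
We use the notation of Nakajima, Verwimp, Wrochna, and \v{Z}ivn\'y~\cite{NVWZ25}. The edges of an $r$-uniform hypergraph are $r$-tuples of vertices. A colouring is \emph{nonmonochromatic} (NAE) if every edge sees at least two colours, and \emph{conflict-free} (CF) if every edge sees some colour exactly once. The problem $\PCSP(\NAE^r_k,\NAE^r_\ell)$ is to distinguish $r$-uniform hypergraphs that have an NAE $k$-colouring from those that have no NAE $\ell$-colouring, and $\PCSP(\CF^r_k,\CF^r_\ell)$ is its CF analogue. Hardness of these problems implies hardness of finding an $\ell$-colouring.

For us $k$ and $r$ are constants, but $\ell$ is a function of the number $N$ of vertices. A problem is \emph{quasi-\NP-hard} if 3-SAT reduces to it in deterministic time $2^{(\log n)^{O(1)}}$.

\paragraph{Nonmonochromatic colourings}
The first main theorem of~\cite{NVWZ25}, originally due to Dinur, Regev, and Smyth~\cite{DRS05}, states that $\PCSP(\NAE^r_k,\NAE^r_\ell)$ is \NP-hard for all constant $2\leq k\leq\ell$ and $r\geq3$. For growing $\ell$, Bhangale~\cite{Bha18} proved \NP-hardness with $\ell=(\log N)^{\delta}$ for some $\delta>0$, when $k=2$ and $r\geq4$. We know of no \NP-hardness result with superpolylogarithmic $\ell$, for any constants $k$ and $r$. Our main result provides one.

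\begin{restatable}{theorem}{main}\label{thm:main}
$\PCSP(\NAE^r_k,\NAE^r_\ell)$ is \NP-hard for $\ell=2^{(\log N)^\gamma}$, for all constant $k\geq2$, $r\geq6$ and $0<\gamma<\max\{1/5,\,1-6/r\}$.
\end{restatable}

In particular, for every $\varepsilon>0$, it is \NP-hard to colour 2-colourable hypergraphs of some constant uniformity with $2^{(\log N)^{1-\varepsilon}}$ colours. As $N$ colours always suffice, the exponent cannot exceed~1.

More was known under quasi-polynomial reductions. Superpolylogarithmic hardness was first obtained in~\cite{GHHSV17}. After work of Khot and Saket~\cite{KS14} and Varma~\cite{Var15}, Huang~\cite{Hua15} reached $\ell=2^{(\log N)^{1/10-o(1)}}$ for $(k,r)=(2,8)$. Theorem~\ref{thm:main} improves on this in the exponent, the uniformity and the complexity assumption simultaneously.

For the smallest parameters the known bounds are much weaker. They are $\Omega(\log N/\log\log N)$ for $(k,r)=(2,4)$~\cite{Sak14,Bha18}, and $(\log N)^{\Omega(1/\log\log\log N)}$ for $(3,3)$~\cite{GHHSV17}. Recently $\Omega((\log N)^{1/8})$ was obtained for $(2,3)$~\cite{BKR26}. We improve all these cases but the last.

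\begin{restatable}{theorem}{quasi}\label{thm:quasi}
$\PCSP(\NAE^r_k,\NAE^r_\ell)$ is quasi-\NP-hard for $\ell=2^{(\log N)^\gamma}$, for all constant $k\geq2$, $r\geq3$ and $0<\gamma<1/8$, except possibly when $k=2$ and $r=3$.
\end{restatable}

\paragraph{Conflict-free colourings}
The complexity of $\PCSP(\CF^r_k,\CF^r_\ell)$ for constant $\ell$ and $r\geq3$ was classified in~\cite{NVWZ25}. In particular, the problem is \NP-hard whenever $k\geq3$. Our reductions extend to this setting.

\begin{restatable}{theorem}{cf}\label{thm:cf}
Let $\ell=2^{(\log N)^\gamma}$. If $0<\gamma<1$, then $\PCSP(\CF^r_k,\CF^r_\ell)$ is \NP-hard for all sufficiently large constants $k$ and $r$. If $0<\gamma<1/8$, then it is quasi-\NP-hard for all constant $k\geq3$ and $r\geq3$.
\end{restatable}

\paragraph{Techniques}
The proofs in~\cite{DRS05,NVWZ25} use long codes and Kneser graphs. We work instead with linear functionals, whose encodings are exponentially shorter. The price is that a linear combination of assignments passes every linear test. This is the \emph{superposition} phenomenon of Khot and Saket~\cite{KS14}.

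We first construct a linear system with many short \emph{blocks} of variables. In the intended solution every block is a unit vector. If the input formula is unsatisfiable, then every solution has large support on all but an exponentially small fraction of the blocks. Since this system is linear, it can be composed with itself in the manner of the low-error PCPs of Dinur, Fischer, Kindler, Raz, and Safra~\cite{DFKRS11}, and superpositions cause no further difficulty. The recursive reading of low-degree polynomials in Section~\ref{sec:games} is their idea. The test for vanishing on a grid goes back to Ben-Sasson and Sudan~\cite{BS08}, and a constant-query form appears in~\cite{ABSSW25}.

Finally, we build hypergraphs whose edges add noise to a single block. These tests descend from those of~\cite{Has01,GHS02,GHHSV17}. In uniformity~3, a polynomial form of the cap set theorem takes over the role of layered label cover.

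Three natural goals are not reached here: hardness with $N^{\Omega(1)}$ colours, an extension of Theorem~\ref{thm:main} to $r\leq5$, and the case $(k,r)=(2,3)$ of Theorem~\ref{thm:quasi}.

\section{Preliminaries}

Logarithms are binary, $n$ is the size of the input 3-CNF formula $\varphi$, and $n$ is assumed to be large. We write $\F=\F_p$ with $p\in\{2,3\}$, and $\zeta=e^{2\pi i/p}$. For a function $f$ on a finite $\F$-space $U$ and a functional $\alpha\in U^*$, let $\hat f(\alpha)=\E_x f(x)\zeta^{-\alpha(x)}$. Degree means total degree.

\begin{lemma}\label{lem:pad}
The following operations preserve both $k$-colourability and non-$\ell$-colourability.
\begin{enumerate}
\item For NAE and CF colourings, one can make the vertices of every edge distinct, multiplying the number of vertices by $r\ell$.
\item One can raise the uniformity by any constant for NAE colourings, and by any constant greater than~1 for CF colourings, with polynomial growth in size.
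\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $r\ell$ copies of each vertex, and replace each edge by all corresponding tuples of distinct copies. In an $\ell$-colouring every vertex has $r$ copies of one colour, which gives an $\ell$-colouring of the original hypergraph. For (ii), repeat an entry of each edge in the NAE case. In the CF case, as in~\cite{NVWZ25}, append to each edge a new vertex repeated at least twice.
\end{proof}

We therefore allow repeated vertices in edges, and apply Lemma~\ref{lem:pad}(i) at the very end.

\begin{lemma}\label{lem:avg}
For random variables $F\geq0$ and $Y$ we have $\E[F\cdot\E[F\mid Y]]\geq(\E F)^2$. If $f,g:U\to[0,1]$, and $x\in U$ and $z\in U'$ are independent and uniform, where $U'$ is a subspace, then $\E f(x)g(x+z)\geq(\E fg)^2$.
\end{lemma}
\begin{proof}
The first expectation equals $\E[\E[F\mid Y]^2]$. For the second claim, use $f,g\geq fg$ and let $Y$ be the coset $x+U'$.
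\end{proof}

We rely on four known theorems. An instance of \emph{label cover} is a bipartite multigraph with a map $\pi:\Sigma\to\Sigma$ on each edge. An edge is satisfied if $\pi$ sends the label of its left end to the label of its right end.

\begin{theorem}[\cite{MR10,DS14}]\label{thm:lc}
One can map $\varphi$ in polynomial time to an instance of label cover with $|\Sigma|\leq2^{\sqrt{\log n}}$ that is satisfiable if $\varphi$ is, and in which otherwise no labelling satisfies more than a $(\log n)^{-3}$ fraction of the edges.
\end{theorem}

Indeed, \cite{MR10} gives soundness $\varepsilon$ with $\log|\Sigma|\leq\varepsilon^{-O(1)}$. Take $\varepsilon=(\log n)^{-\delta}$ for a small constant $\delta>0$, and repeat a constant number of times using the bound $(4\varepsilon)^{j/4}$ of~\cite{DS14} for $j$ repetitions.

\begin{theorem}[\cite{Lov09}]\label{thm:prg}
For all $d$ and $\eta>0$ there is an explicit multiset in $\F^d$ of size $(d/\eta)^{O(1)}$ such that, for every polynomial $Q$ of degree at most~2, the averages of $\zeta^{Q}$ over the multiset and over $\F^d$ differ by at most $\eta$.
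\end{theorem}

\begin{theorem}[\cite{FL17}]\label{thm:fl}
If a subset of an $\F_3$-space has density $\varepsilon$, then it contains all three entries of a uniformly random solution of $x+y+z=0$ with probability at least $(\varepsilon/3)^{14}$.
\end{theorem}

\begin{theorem}[\cite{RS97}; see \cite{MR08}]\label{thm:ldt}
There is a constant $0<\kappa\leq1/10$ such that the following holds for large $q$, $3\leq\nu\leq q^\kappa$, $d\leq q^\kappa$ and $q^{-\kappa}\leq\delta\leq1/2$. Let $f:\F_q^\nu\to\F_q$, and assign a polynomial of degree at most $d$ to every affine plane. Then there is a list of at most $2/\delta$ polynomials on $\F_q^\nu$ of degree at most $d$ with the following property. For a random plane and a random point on it, the probability that $f$ agrees at this point with the polynomial of the plane, but with no polynomial on the list, is at most $2\delta$.
\end{theorem}

We need the following standard consequence. Fix distinct elements $\theta_0,\theta_1,\ldots$ of $\F_q$. A \emph{random manifold through} $x_1,\ldots,x_J\in\F_q^\nu$ is the map
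\[
M:\F_q^3\to\F_q^\nu,\qquad M(y_0,y_1,y_2)=\Gamma(y_0)+y_1w_1+y_2w_2 ,
\]
where $w_0,w_1,w_2\in\F_q^\nu$ are independent and uniform, and $\Gamma$ is the curve of degree at most $J$ with $\Gamma(\theta_0)=w_0$ and $\Gamma(\theta_i)=x_i$ for $i\in[J]$.

\begin{lemma}\label{lem:reader}
Let $q,\nu,d,\delta,f$ be as in Theorem~\ref{thm:ldt}. There is a list $\Lambda$ of at most $\delta^{-3}$ polynomials of degree at most $d$, depending only on $f$, $d$ and $\delta$, with the following property. Let $M$ be a random manifold through any $J\leq q^\kappa$ given points, let $P_M$ be a trivariate polynomial of degree at most $d$ depending on $M$, and let $y\in\F_q^3$ be uniform. Then
\[
\Pr\big[P_M(y)=f(M(y))\text{ and }P_M\neq Q\circ M\text{ for all }Q\in\Lambda\big]\leq6\delta .
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ consist of all polynomials of degree at most $d$ that agree with $f$ on at least a $\delta^2$ fraction of the points. Two of them agree on at most a $d/q$ fraction, so $|\Lambda|\leq2\delta^{-2}$ by inclusion--exclusion. In Theorem~\ref{thm:ldt}, the listed polynomials outside $\Lambda$ account for at most a $2\delta$ fraction of the points. Hence its conclusion holds with the list $\Lambda$ and error $4\delta$, for every assignment to the planes. By averaging it also holds for randomised assignments.

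Outside an event of probability $(J+2)/q\leq\delta$, the map $M(y_0,\cdot,\cdot)$ parametrises a uniformly random plane, to which we assign $P_M(y_0,\cdot,\cdot)$. So, except with probability $5\delta$, the equality $P_M(y)=f(M(y))$ implies $P_M(y)=Q(M(y))$ for some $Q\in\Lambda$. The probability that this happens for some $Q\in\Lambda$ with $P_M\neq Q\circ M$ is at most $|\Lambda|Jd/q\leq\delta$.
\end{proof}

\section{Proofs of hardness}

\subsection{Linear systems with heavy blocks}

We call a vector over $\F$ \emph{$L$-light} if its entries sum to~1 and at most $L$ of them are nonzero. The next lemma is our way of showing that a random vector is rarely light.

\begin{lemma}\label{lem:translates}
Let $H$ be even and $m=p^R\geq16H$. Let $\beta_1,\ldots,\beta_H:\F^R\to\F$ each have a nonzero sum of values, and let $z_1,\ldots,z_H\in\F^R$ be independent and uniform. Then $\sum_j\beta_j(\cdot-z_j)$ equals any given function with probability at most $2^{-H}$.
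\end{lemma}
\begin{proof}
In the group algebra of $\F^R$ over $\F$, the $p$-th power of $\beta_j$ is the nonzero scalar $\sum_y\beta_j(y)$. Hence $\beta_j$ is invertible, and its $m$ translates form a basis. For a uniform $\lambda:\F^R\to\F$, the function $z\mapsto\langle\lambda,\beta_j(\cdot-z)\rangle$ is therefore uniform. By Fourier inversion and H\"older's inequality, the probability in question is at most
\[
\E_\lambda\prod_{j=1}^H\Big|\E_z\zeta^{\langle\lambda,\beta_j(\cdot-z)\rangle}\Big|
\leq\E_\lambda\Big|\E_z\zeta^{\lambda(z)}\Big|^H .
\]
Expand the last power as an average over $z_1,\ldots,z_H$. A term vanishes if some value occurs exactly once among them. Otherwise at least $H/2$ of them repeat an earlier value, which has probability at most $2^H(H/m)^{H/2}\leq2^{-H}$.
\end{proof}

\begin{theorem}\label{thm:blocks}
Given $\varphi$ and a sufficiently large $L=O(\log n)$, one can construct in time $n^{O(1)}2^{O(L\log^2L)}$ a system of affine equations over $\F$ and a list of $m$-tuples of its variables, called \emph{blocks}, where $m=O(L\log L)$, such that:
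\begin{enumerate}
\item if $\varphi$ is satisfiable, then some solution makes every block a unit vector;
\item otherwise, every solution makes at most a $2^{-L}$ fraction of the blocks $L$-light.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $H=2\lceil2L\log L\rceil$, and choose $R$ so that $16H\leq m=p^R<48H$.

\emph{The system.} Take the label cover instance from Theorem~\ref{thm:lc}. For every vertex $a$ introduce an unknown vector $X_a\in\F^\Sigma$ whose entries sum to~1. For every edge $(a,a')$ with map $\pi$, require $X_{a'}(\sigma')=\sum_{\pi(\sigma)=\sigma'}X_a(\sigma)$ for all $\sigma'$.

Fix an explicit constant-degree expander whose vertices are the edges of the instance. For a suitable $K=O(L)$, a random walk on $K$ vertices avoids any given set of density at least $1/2$ with probability at most $2^{-L-1}$ (see, e.g., \cite{HLW06}). Let $Z$ be the span of the functions $\Sigma^K\to\F$ that depend on at most $2R+1$ coordinates. Its dimension is at most $(K|\Sigma|+1)^{2R+1}=n^{o(1)}$. Let $f_{i,\sigma}\in Z$ indicate that the $i$-th coordinate equals $\sigma$. For every walk $W$, whose edges have left ends $a_1,\ldots,a_K$, introduce an unknown functional $c_W\in Z^*$, and require $c_W(f_{i,\sigma})=X_{a_i}(\sigma)$ for all $i$ and $\sigma$.

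\emph{The blocks.} Let $\psi_1,\ldots,\psi_R$ be linear combinations of the functions $f_{i,\sigma}$. Draw their coefficient vectors independently from the multiset of Theorem~\ref{thm:prg}, with $\eta=2^{-H}/R$. For $y\in\F^R$, the indicator of $(\psi_1,\ldots,\psi_R)=y$ is
\[
e_y=\prod_{i=1}^R\big(1-(\psi_i-y_i)^{p-1}\big)\in Z .
\]
For each walk $W$ and each choice of $\psi=(\psi_1,\ldots,\psi_R)$, we include a block of variables set equal to $(c_W(e_y))_y$. There are $n^{O(1)}$ walks and $2^{O(R(H+\sqrt{\log n}))}$ choices of $\psi$, which gives the stated size.

For (i), take a satisfying labelling. Let $X_a$ indicate the label of $a$, and let $c_W$ be evaluation at the labels of $a_1,\ldots,a_K$.

For (ii), fix a solution, and call $a$ \emph{heavy} if $X_a$ has at least $H$ nonzero entries. Label every vertex by a random element of the support of its vector. If the left end of an edge is not heavy, then the right end has a nonempty support contained in the image of the left support. So this edge is satisfied with probability at least $H^{-2}$. As $H^{-2}/2>(\log n)^{-3}$, at least half of the edges have a heavy left end. Except with probability $2^{-L-1}$, the walk $W$ thus contains a heavy $a_i$.

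Fix such $W$ and $i$. Take distinct $\sigma_1,\ldots,\sigma_H$ in the support of $X_{a_i}$, and put $f_j=f_{i,\sigma_j}$ and $f_0=1-\sum_jf_j$. Suppose first that the coefficients of $\psi$ are uniform. Then the distribution of $\psi$ is unchanged by adding $\sum_jz_jf_j$ for independent uniform $z_j\in\F^R$. This replaces the block by
\[
\beta_0+\sum_{j=1}^H\beta_j(\cdot-z_j),\qquad\text{where }\beta_j(y)=c_W(f_je_y).
\]
For $j\geq1$ the values of $\beta_j$ sum to $c_W(f_j)\neq0$. By Lemma~\ref{lem:translates}, the block equals any given $\beta$ with probability at most $2^{-H}$.

This probability is the average over $\lambda\in\F^m$ of $\E_\psi\zeta^{\sum_y\lambda_y(c_W(e_y)-\beta_y)}$. The exponent has degree at most~2 in the coefficients of each single $\psi_i$. Replacing the uniform $\psi_i$ by pseudorandom ones, one at a time, therefore changes the probability by at most $R\eta=2^{-H}$. There are at most $(pm)^L$ light vectors, and $(pm)^L2^{1-H}\leq2^{-L-1}$.
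\end{proof}

\subsection{From linear systems to games}\label{sec:games}

Our hypergraphs will be built from the following kind of instance.

\begin{definition}
A \emph{$t$-sided game} over $\F$ consists of the following.
\begin{itemize}[itemsep=1pt]
\item A set of \emph{centres} $\xi$, each with an $\F$-space $U_\xi$ and elements $e_1,\ldots,e_m\in U_\xi$. For $B\subseteq[m]$ we write $e_B=\sum_{y\in B}e_y$, and we put $\one=e_{[m]}$.
\item $t$ disjoint sets of \emph{side questions} $v$, each question having an $\F$-space $V_v$.
\item A list of \emph{tests}, each made of a centre $\xi$, side questions $v_1,\ldots,v_t$ (one from each set), and linear maps $\iota_j:V_{v_j}\to U_\xi$.
\end{itemize}
For $\alpha\in U_\xi^*$, let $|\alpha|$ be the number of $y$ with $\alpha(e_y)\neq0$. We call $\alpha$ \emph{$L$-light} if $\alpha(\one)=1$ and $|\alpha|\leq L$.

A \emph{labelling} chooses functionals $\alpha_\xi\in U_\xi^*$ and $\tau_v\in V_v^*$. It \emph{$L$-satisfies} a test if $\alpha_\xi$ is $L$-light and $\alpha_\xi\circ\iota_j=\tau_{v_j}$ for all $j$. The game is \emph{perfect} if some labelling 1-satisfies all tests. It is \emph{$L$-sound} if no labelling $L$-satisfies more than a $2^{-L}$ fraction of the tests.
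\end{definition}

By averaging, soundness also bounds the expected performance of randomised labellings. A random centre will always mean the centre of a uniformly random test.

\begin{theorem}\label{thm:game}
Fix $t\geq1$. Let $(\log n)^{1/6}\leq L\leq\log n$ and $s=\lceil L\log^2L\rceil$. Given $\varphi$, one can construct a $t$-sided game with $m\leq s$ that is perfect if $\varphi$ is satisfiable and $L$-sound otherwise. All its spaces have dimension at most $\Delta$, and the running time is at most $n^{O(1)}2^{O(\Delta)}$, where:
\begin{enumerate}
\item $\Delta=O(s^7)$ if $t=1$ and $L=\lfloor\log n\rfloor$;
\item $\Delta=O(s^{(t+2)/(t-1)})$ if $t\geq2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:blocks} with $L_1=2\cdot4^tL$ in place of $L$; then $m\leq s$. Let $q=p^s$, and fix a basis of $\F_q$ over $\F$.

\emph{Arithmetisation.} We rewrite the system over $\F_q$. Add the equation $X^p=X$ for every variable $X$. For every block $u$, add a variable $X_u$, and require it to be the combination of the first $m$ basis elements whose coefficients are the entries of the block. With auxiliary variables, we may assume that each equation has the form
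\[
\lambda_0X_A^p+\lambda_1X_A+\lambda_2X_B+\lambda_3X_C+\lambda_4=0 .
\]
There are $n_1=n^{O(1)}2^{O(s)}$ variables and equations.

Choose $\Omega\subseteq\F_q$ of size $\omega$, where $\omega=2$ in case (i) and $\omega=\lceil q^{\kappa/(3t)}\rceil$ in case (ii). After padding, index both the variables and the equations by $\Omega^\nu$, with $\nu=2+\lceil\log n_1/\log\omega\rceil$. Then $\lambda_i,A,B,C$ are functions of the index $x\in\Omega^\nu$ of an equation. Extend them to polynomial maps on $\F_q^\nu$ of degree at most $\nu\omega$. Let $g(x)\in\F_q^\nu$ have coordinates $g_i(x)=\prod_{a\in\Omega}(x_i-a)$. For a polynomial $T(x,z)$ on $\F_q^\nu\times\F_q^\nu$, write $G=T(\cdot,0)$ and consider the equation
\begin{equation}\label{eq:check}
\lambda_0G(A)^p+\lambda_1G(A)+\lambda_2G(B)+\lambda_3G(C)+\lambda_4=T(x,g(x))-T(x,0),
\end{equation}
where $\lambda_i,A,B,C$ are evaluated at $x$.

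Given a solution of the system, let $G$ be its extension of degree at most $\nu\omega$. The left side of~\eqref{eq:check} then vanishes on $\Omega^\nu$. Division by the $g_i$ writes it as $\sum_ig_iQ_i$, with each $Q_i$ of degree at most $4(\nu\omega)^2$. So $T_1=G+\sum_iz_iQ_i$ satisfies~\eqref{eq:check} identically, and has degree at most $d_1=4(\nu\omega)^2+1$.

Conversely, suppose $T$ has degree at most $q^\kappa$. If~\eqref{eq:check} holds for all $x$, then $G$ restricted to $\Omega^\nu$ is a solution, since the right side vanishes there. Otherwise~\eqref{eq:check} holds for at most a $4\nu\omega q^{\kappa-1}\leq2^{-L_1}$ fraction of $x\in\F_q^\nu$.

\emph{Lowering the degree.} Put $\nu_1=2\nu$ and $D_j=(5+j)d_j$. In case (ii), let $\mu=\lceil2s^{1/(t-1)}\rceil$, and define the following for $j<t$. Let $\omega_j=\lfloor D_j^{1/\mu}\rfloor+1$, and let $\phi_j:\F_q^3\to\F_q^{\nu_{j+1}}$ list the powers $y_i^{\omega_j^a}$ of the three coordinates, for all $a\geq0$ with $\omega_j^a\leq D_j$. Then $3\leq\nu_{j+1}\leq3\mu$, and $\phi_j$ has degree at most $D_j$. Writing exponents in base $\omega_j$ shows that every trivariate polynomial of degree at most $D_j$ equals $T\circ\phi_j$ for some $T$ of degree at most $d_{j+1}=3\mu\omega_j$.

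In both cases $D_j\leq q^{\kappa/t}\leq2^s$ for all $j$. In case (i) we have $\nu=O(s)$, so $D_t=O(s^2)$. In case (ii) we have $\log D_{j+1}\leq(\log D_j)/\mu+O(\log\mu)$. Hence $\log D_{t-1}<\mu$, so $\omega_{t-1}=2$ and $D_t=O(\mu)$.

\emph{The tests.} Choose $x\in\F_q^\nu$ and a block $u$ uniformly. Identifying $u$ with the index of $X_u$, form the first list of six points
\[
(A(x),0),\quad(B(x),0),\quad(C(x),0),\quad(x,g(x)),\quad(x,0),\quad(u,0).
\]
For $j=1,\ldots,t$, the $j$-th list has $5+j$ points of $\F_q^{\nu_j}$. Choose a random manifold $M_j$ through them, and then a uniform $y^j\in\F_q^3$. If $j<t$, the next list is
\[
\phi_j(\theta_1,0,0),\ \ldots,\ \phi_j(\theta_{5+j},0,0),\ \phi_j(y^j).
\]
Let $\id_1$ be empty, and let $\id_{j+1}$ record all random choices up to and including $M_j$, but not $y^j$. The centre of the test is $\xi=\id_{t+1}$. Its side questions are $v_j=(j,\id_j,M_j(y^j))$.

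For a trivariate polynomial $P$ of degree at most $D_t$, put $P_i=P(\theta_i,0,0)$, and let $e_y(P)$ be the $y$-th coordinate of $P_6$ in our basis. Call $P$ \emph{admissible} if $\sum_{y\leq m}e_y(P)=1$ and~\eqref{eq:check} holds when $P_1,\ldots,P_5$ replace the values of $T$ at the first five points of the first list. These conditions are affine over $\F$, because $X\mapsto X^p$ is $\F$-linear. Let $U_\xi$ be the space of $\F$-affine functions of $P$, modulo the span of the functions whose vanishing expresses admissibility. The functionals with $\alpha(\one)=1$ are then exactly the evaluations at admissible polynomials.

Let $V_{v_j}$ be the $\F$-dual of $\F_q$, so that a label of $v_j$ is an element of $\F_q$. Let $\iota_j$ be composition with $P\mapsto P_{6+j}$ for $j<t$, and with $P\mapsto P(y^t)$ for $j=t$.

The dimensions are $O(D_t^3s)$, as claimed. There are $n^{O(1)}2^{O(s)}q^{O(\nu_1+\cdots+\nu_t)}$ tests. This is $n^{O(1)}2^{O(s^2)}$ in case (i) and $n^{O(1)}2^{O(\mu s)}$ in case (ii).

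\emph{Completeness.} Take $T_1$ as above, for a solution whose blocks are unit vectors. Inductively choose $T_{j+1}$ of degree at most $d_{j+1}$, depending only on $\id_{j+1}$, with $T_{j+1}\circ\phi_j=T_j\circ M_j$. Label $\xi$ by $T_t\circ M_t$ and $v_j$ by $T_j(M_j(y^j))$. This 1-satisfies every test.

\emph{Soundness.} Let $\varphi$ be unsatisfiable, and fix a labelling. For each value of $\id_j$, the labels of the side questions define a function $f_j:\F_q^{\nu_j}\to\F_q$ (extended arbitrarily to unused points). Let $\Lambda_j$ be its list from Lemma~\ref{lem:reader}, for the degree $D_jD_{j+1}\cdots D_t\leq q^\kappa$ and the error parameter $\delta_j=2^{-2\cdot4^{t-j}L}$.

The \emph{candidates} at level $j<t$ are the polynomials $Q\circ\phi_j$ with $Q\in\Lambda_{j+1}$. The only candidate at level $t$ is the polynomial $P$ labelling $\xi$ (or zero, if $\alpha_\xi(\one)\neq1$). The candidates at level $j$ have degree at most $D_j\cdots D_t$ and are determined before $y^j$ is chosen. Condition on the choices preceding $M_j$ and apply Lemma~\ref{lem:reader} to each candidate. Since $\delta_{j+1}^{-3}\delta_j=\delta_{j+1}\leq2^{-2L}$, the following holds except with probability $6t\cdot2^{-2L}$:
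\begin{quote}
for every $j$, every candidate $P'$ at level $j$ with $P'(y^j)=f_j(M_j(y^j))$ equals $Q\circ M_j$ for some $Q\in\Lambda_j$.
\end{quote}
Suppose that this holds and that the test is $L$-satisfied. We claim that, for each $j$, some $Q_j\in\Lambda_j$ takes the values $P_1,\ldots,P_{5+j}$ on the $j$-th list. For $j=t$ this follows from $P(y^t)=f_t(M_t(y^t))$. Given $Q_{j+1}$, the candidate $Q_{j+1}\circ\phi_j$ takes the value $P_i$ at $(\theta_i,0,0)$ for $i\leq5+j$, and the value $P_{6+j}=f_j(M_j(y^j))$ at $y^j$. It therefore equals $Q_j\circ M_j$ for a suitable $Q_j$.

Thus some $T\in\Lambda_1$ satisfies~\eqref{eq:check} at $x$, and the first $m$ coordinates of $T(u,0)$ form an $L$-light vector. The list $\Lambda_1$ does not depend on $x$ or $u$. For each $T$ this event has probability at most $2^{-L_1}$: by Theorem~\ref{thm:blocks} if~\eqref{eq:check} holds for all $x$, and by the bound above otherwise. As $|\Lambda_1|2^{-L_1}\leq2^{-2L}$, at most a $(6t+1)2^{-2L}\leq2^{-L}$ fraction of the tests are $L$-satisfied.
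\end{proof}

\subsection{Hardness of promise nonmonochromatic colouring}

We turn games into hypergraphs in three ways. The first is the most economical in size, the second saves one vertex per edge, and the third reaches uniformity~3.

\begin{lemma}\label{lem:binary}
Consider a $t$-sided game over $\F_2$ with $S$ tests, dimensions at most $\Delta$, and $m\leq\Delta$. One can construct the following hypergraphs, both of which are 2-colourable if the game is perfect.
\begin{enumerate}
\item In time $(S2^\Delta)^{O(1)}$, a $(2t+3)$-uniform hypergraph that needs $2^{\Omega(L)}$ colours if the game is $L$-sound.
\item In time $(S2^{m\Delta})^{O(1)}$, a $(2t+2)$-uniform hypergraph that needs $2^{\Omega(L/\log(m+1))}$ colours if the game is $L$-sound. Its edges consist of $t+1$ pairs, and in the perfect case the 2-colouring splits some pair of every edge.
\end{enumerate}
\end{lemma}
\begin{proof}
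In both constructions, each centre has a space $Y_\xi$ and a linear map $z\mapsto[z]$ from $U_\xi$ to $Y_\xi$. The vertices are the pairs $(\xi,x)$ with $x\in Y_\xi$.

An edge is specified by a test, elements $b_j\in V_{v_j}$ for $j\in[t]$, and some further choices. Put $b=\sum_j\iota_j(b_j)\in U_\xi$. For each $j$, the edge contains a \emph{side pair}
\[
(\xi',x'),\qquad(\xi',x'+[\iota'_j(b_j)]),
\]
where $\xi'$ and $\iota'_j$ come from any test with the same $j$-th side question $v_j$, and $x'\in Y_{\xi'}$ is arbitrary. The remaining vertices of the edge lie over $\xi$, and will be described below. Under a perfect labelling, our colouring will give different colours to the $j$-th side pair exactly when $\tau_{v_j}(b_j)=1$. For completeness it will thus suffice to treat the case $\alpha_\xi(b)=0$.

For soundness, fix an $\ell$-colouring. Let $\mu_\xi$ denote the density of a colour class $I$ in $Y_\xi$, and choose $I$ with $\E\mu_\xi\geq1/\ell$. We also write $I$ for its indicator function on the relevant space $Y_\xi$. Let $h_j(b_j)$ be the probability that the $j$-th side pair lies in $I$, for a random test containing $v_j$ and a uniform $x'$. The function $h_j$ depends only on $v_j$. It is an average of autocorrelations, so
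\[
\hat h_j\geq0,\qquad\sum_\tau\hat h_j(\tau)=h_j(0)\leq1,\qquad\hat h_j(0)\geq\E[\mu_\xi^2\mid v_j].
\]
From now on the test, $x\in Y_\xi$ and the $b_j$ are uniformly random. Put $h=\prod_jh_j(b_j)$. For a functional $\chi$ defined on the images of all $\iota_j$, put
\[
w(\chi)=\E_{b_1,\ldots,b_t}\big[h\cdot(-1)^{\chi(b)}\big]=\prod_j\hat h_j(\chi\circ\iota_j).
\]
Suppose each centre picks the label $\chi$ with probability at least $\pi_\xi(\chi)$, and each side question $v_j$ picks $\tau$ with probability at least $\hat h_j(\tau)$. Then $L$-soundness gives
\begin{equation}\label{eq:sound}
\E\sum_{\chi\text{ $L$-light}}\pi_\xi(\chi)\,w(\chi)\leq2^{-L}.
\end{equation}
In the Fourier expansion of the next expectation all terms are nonnegative. Keeping only the trivial character, and applying Lemma~\ref{lem:avg} $t$ times, we get
\begin{equation}\label{eq:base}
\E\big[I(x)I(x+[b])\,h\big]\geq\E\Big[\mu_\xi^2\prod_j\E[\mu_\xi^2\mid v_j]\Big]\geq\ell^{-2^{t+1}}=:\delta .
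\end{equation}

\emph{Construction (i).} Let $Y_\xi=U_\xi$ and $[z]=z$. The remaining vertices of an edge are
\[
x,\qquad x+e_B,\qquad x+b+\one+e_{B'},
\]
for any $x\in U_\xi$ and $B'\subseteq B\subseteq[m]$. Given a perfect labelling, colour $(\xi,x)$ by $\alpha_\xi(x)$, and suppose $\alpha_\xi(b)=0$. If $\alpha_\xi(e_B)=1$, the first two vertices get different colours. Otherwise $\alpha_\xi(e_{B'})=0$, and the first and third do.

For soundness, let $B$ be uniform, let $B'$ be a uniform subset of $B$, and put $A_B(x)=I(x)I(x+e_B)$. For $\lambda\in\F_2$ let
\[
\Theta_\lambda=\E\big[A_B(x)\,I(x+b+\lambda\one+e_{B'})\,h\big].
\]
Since $I$ contains no edge, $\Theta_1=0$. Both $e_B$ and, for fixed $B$, $e_{B'}$ are uniform in subspaces. Starting from~\eqref{eq:base}, we apply Lemma~\ref{lem:avg} and Jensen's inequality first to introduce $I(x+e_B)$, and then to add $e_{B'}$ to $x+b$. This gives $\Theta_0\geq\delta^4$. On the other hand,
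\[
\Theta_0-\Theta_1=2\,\E\sum_{\alpha(\one)=1}\hat A_B(\alpha)\,\hat I(\alpha)\,w(\alpha)\cdot\mathbb{I}\big[\alpha(e_y)=0\text{ for all }y\in B\big].
\]
The indicator has expectation $2^{-|\alpha|}$ over $B$. By Cauchy--Schwarz, Parseval, and $w\leq1$,
\[
\delta^8/4\leq\E\sum_{\alpha(\one)=1}\hat I(\alpha)^2\,w(\alpha)\,2^{-|\alpha|}\leq2^{-L}+2^{-L},
\]
where the light terms are bounded by~\eqref{eq:sound} with $\pi_\xi=\hat I^2$. Hence $\ell\geq2^{\Omega(L)}$.

\emph{Construction (ii).} Let $E_y\subseteq U_\xi$ be the span of all $e_{y'}$ with $y'\neq y$, and let $Y_\xi=\prod_{y\in[m]}U_\xi/E_y$. Let $[z]_B$ have entry $z$ in the positions $y\in B$ and $0$ elsewhere, and put $[z]=[z]_{[m]}$. The remaining pair of an edge is
\[
x,\qquad x+[b+\one]+[b]_B,
\]
for any $x\in Y_\xi$ and $B\subseteq[m]$. Given a perfect labelling, let $y$ be the unique index with $\alpha_\xi(e_y)=1$, and colour $(\xi,x)$ by $\alpha_\xi(x_y)$. This is well defined, since $\alpha_\xi$ vanishes on $E_y$. The $y$-th entries of the two vertices above differ by $\one$ or by $b+\one$. So they get different colours when $\alpha_\xi(b)=0$.

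For soundness, let $B$ be uniform, put $z=b+\lambda\one$, and let
\[
\Theta_\lambda=\E\big[I(x)\,I(x+[z]+[z+\one]_B)\,h\big].
\]
Again $\Theta_1=0$. For fixed $z$, the element $[z+\one]_B$ is uniform in a subspace, so $\Theta_0\geq\delta^2$ by~\eqref{eq:base}, Lemma~\ref{lem:avg} and Jensen's inequality.

A functional on $Y_\xi$ is a tuple $\alpha=(\alpha_y)_y$ with $\alpha_y\in U_\xi^*$ vanishing on $E_y$. Restrict the $\alpha_y$ to the span of $\one$ and the images of the $\iota_j$. Let $C(\alpha)$ be the span of these restrictions, and let $\rho(\alpha)$ be its dimension. Then
\begin{align*}
\E_{x,B}I(x)I(x+[z]+[z+\one]_B)
&=\sum_\alpha\hat I(\alpha)^2(-1)^{\sum_y\alpha_y(\one)}\,\mathbb{I}\big[\alpha_y(z+\one)=0\text{ for all }y\big]\\
&=\sum_\alpha\hat I(\alpha)^2(-1)^{\sum_y\alpha_y(\one)}\,2^{-\rho(\alpha)}\sum_{\chi\in C(\alpha)}(-1)^{\chi(z+\one)} .
\end{align*}
Consequently,
\[
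\delta^2\leq\Theta_0-\Theta_1\leq2\,\E\sum_\alpha\hat I(\alpha)^2\,2^{-\rho(\alpha)}\sum_{\chi\in C(\alpha),\ \chi(\one)=1}w(\chi).
\]
The innermost sum is at most~1, because its distinct terms have distinct tuples $(\chi\circ\iota_j)_j$. Let $L'=\lfloor L/(2\log(m+1))\rfloor$. The terms with $\rho(\alpha)>L'$ contribute at most $2^{1-L'}$.

If $\rho(\alpha)\leq L'$, then every $\chi\in C(\alpha)$ is the restriction of $\alpha_J=\sum_{y\in J}\alpha_y$ for some $J$ with $|J|\leq L'$. We have $|\alpha_J|\leq|J|$, so $\alpha_J$ is $L$-light whenever $\chi(\one)=1$. Let the centre sample $\alpha$ with probability $\hat I(\alpha)^2$, choose $J$ uniformly among the at most $(m+1)^{L'}\leq2^{L/2}$ possible sets, and take the label $\alpha_J$. By~\eqref{eq:sound}, these terms contribute at most $2^{1-L/2}$. Thus $\delta^2\leq2^{2-L'}$, as required.
\end{proof}

For uniformity~3 we need a replacement for Lemma~\ref{lem:avg} in which the noise is not uniform in a subspace. Its proof uses the rank argument known from the Sperner capacity of the cyclic triangle~\cite{Blo93}.

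\begin{lemma}\label{lem:zeroone}
There is a constant $C\geq1$ such that the following holds. Let $U$ be an $\F_3$-space, let $e_1,\ldots,e_m\in U$, and let $f,g:U\to[0,1]$ have $\E fg=\varepsilon$. Then for some $\eta\in[1/40,1/2]$,
\[
\E_{x,B}f(x)g(x+e_B)\geq(\varepsilon/2)^C,
\]
where $B$ contains each element of $[m]$ independently with probability $\eta$.
\end{lemma}
\begin{proof}
Assume $\varepsilon>0$. The set $A=\{x:f(x)g(x)\geq\varepsilon/2\}$ has density at least $\varepsilon/2$. Choose $d=O(\log(2/\varepsilon))$ with $(\varepsilon/4)3^d>2\cdot2.5^d$. Form disjoint random sets $B_1,\ldots,B_d$ by independently placing each element of $[m]$ in each particular $B_i$ with probability $1/(2d)$. For a uniform $x\in U$, put $\Psi(a)=x+\sum_ia_ie_{B_i}$ for $a\in\F_3^d$. With probability at least $\varepsilon/4$, the set $A'=\Psi^{-1}(A)$ has more than $2\cdot2.5^d$ elements.

We claim that then some $a,a'\in A'$ have $a'-a\in\{0,1\}^d$ with at least $d/20$ ones. Suppose not, and join distinct elements of $A'$ whose difference, in either order, lies in $\{0,1\}^d$. At most $1.22^d$ vectors in $\{0,1\}^d$ have fewer than $d/20$ ones. So this graph has an independent set of size at least $|A'|/(2\cdot1.22^d)>2^d$. On that set, the matrix $\prod_i(1+a'_i-a_i)$ over $\F_3$ is the identity. But it has rank at most $2^d$, a contradiction.

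Hence one fixed pair $a,a'$ as in the claim lies in $A'$ with probability at least $9^{-d}\varepsilon/4$. The pair $(\Psi(a),\Psi(a'))$ is distributed as $(x,x+e_B)$ for some $\eta\in[1/40,1/2]$, and $f,g\geq\varepsilon/2$ on $A$.
\end{proof}

\begin{lemma}\label{lem:ternary}
Consider a 1-sided game over $\F_3$ with $S$ tests, dimensions at most $\Delta$, and $m\leq\Delta$. Given a sufficiently large $L$, one can construct in time $(S3^\Delta)^{O(L)}$ a 3-uniform hypergraph that is 3-colourable if the game is perfect, and needs $2^{\Omega(L)}$ colours if it is $L$-sound.
\end{lemma}
\begin{proof}
Let $Z$ be the direct sum of all the spaces $U_\xi$ and $V_v$, modulo the relations $b=\iota(b)$ coming from the tests. We use the same names for elements of these spaces and their images in $Z$. The vertices are all sums of $L$ elements of $\bigcup_\xi U_\xi$. Three vertices form an edge if they sum to $-(\one+e_B)$ for some centre and some $B\subseteq[m]$. A perfect labelling defines a functional on $Z$ that takes the value 1 or 2 on each $\one+e_B$. This functional is a 3-colouring, since a monochromatic triple sums to zero.

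For soundness, fix an $\ell$-colouring. For $i\in[L]$, independently choose a test $(\xi_i,v_i)$ and a uniform $w_i\in U_{\xi_i}$. Consider the linear map
\[
\prod_i(\F_3\times V_{v_i})\to Z,\qquad(a_i,b_i)_i\mapsto\sum_i(a_iw_i+b_i),
\]
whose image consists of vertices. The preimage of some colour class $I$ has expected density at least $1/\ell$. Take a uniformly random triple with sum zero in the domain. By Theorem~\ref{thm:fl} and Jensen's inequality, it is mapped into $I$ with probability at least $2\delta$, where $\delta=(3\ell)^{-14}/2$.

Call $i$ \emph{special} if the three values of $a_i$ in this triple are $1,2,0$, in this order. No index is special with probability $(8/9)^L$. We may assume that this is at most $\delta$, as otherwise $\ell\geq2^{\Omega(L)}$. So for some $i$, conditioned on $i$ being special, the triple is mapped into $I$ with probability at least $\delta/L$. Fix the choices at all other indices so that this remains true. They contribute elements $x_0,y_0,z_0$ with sum zero. Index $i$ contributes $x$, $-x-b$ and $b$, where $x\in U_\xi$ and $b\in V_v$ are independent and uniform and $(\xi,v)$ is a random test.

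Put $f(x)=I(x_0+x)$ and $g(x)=I(y_0-x)$ on $U_\xi$, and $h(b)=I(z_0+b)$ on $V_v$. Note that $f$ and $g$ depend only on $\xi$, and $h$ depends only on $v$. For each test, let $g'(x)=\E_bg(x+b)h(b)$ and $\varepsilon=\E fg'$. The average of $\varepsilon$ over the tests is at least $\delta/L$. Since $I$ contains no edge, $f(x)g'(x+e_B+\one)=0$ for all $x$ and $B$.

Apply Lemma~\ref{lem:zeroone} to $f$ and $g'$. We have $|\hat g'(\alpha)|=|\hat g(\alpha)|\,|\hat h(\alpha\circ\iota)|$ and $|1-\eta+\eta\zeta^{\pm1}|^2=1-3\eta(1-\eta)\leq0.93$. Therefore
\[
(\varepsilon/2)^C\leq\E_{x,B}f(x)\big(g'(x+e_B)-g'(x+e_B+\one)\big)
\leq2\sum_{\alpha(\one)\neq0}|\hat f(\alpha)|\,|\hat g(\alpha)|\,|\hat h(\alpha\circ\iota)|\,0.93^{|\alpha|/2}.
\]
The terms for $\alpha$ and $-\alpha$ are equal. By Cauchy--Schwarz and Jensen's inequality,
\[
\Big(\frac{\delta}{2L}\Big)^{2C}\leq8\,\E\sum_{\alpha(\one)=1}|\hat g(\alpha)|^2\,|\hat h(\alpha\circ\iota)|^2\,0.93^{|\alpha|}\leq8\,(2^{-L}+0.93^L).
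\]
In the last step, the light terms are bounded by applying soundness to the labelling that samples according to $|\hat g|^2$ and $|\hat h|^2$. Hence $\ell\geq2^{\Omega(L)}$.
\end{proof}

\main*
\begin{proof}
It suffices to treat $k=2$. Suppose first that $r\geq7$, and let $t=\lfloor(r-3)/2\rfloor\geq2$. Apply Theorem~\ref{thm:game}(ii) with $p=2$, choosing $L$ so that $s=\Theta((\log n)^{(t-1)/(t+2)})$. We may take $\Delta=\Theta(\log n)$, so Lemma~\ref{lem:binary}(i) runs in polynomial time. It gives a $(2t+3)$-uniform hypergraph that is 2-colourable if $\varphi$ is satisfiable, and otherwise has no $\ell$-colouring for some $\ell\leq n$ with
\[
\log\ell=\Omega(L)=(\log n)^{(t-1)/(t+2)-o(1)}.
\]
After applying Lemma~\ref{lem:pad} we still have $N\leq n^{O(1)}$. Finally, $(t-1)/(t+2)=1-3/(t+2)$ is at least $1/4$ and at least $1-6/r$.

For $r=6$, take $t=2$ and $s=\Theta((\log n)^{1/5})$. Then $m\Delta=O(s^5)=O(\log n)$, so Lemma~\ref{lem:binary}(ii) runs in polynomial time. It gives $\log\ell=(\log n)^{1/5-o(1)}$.
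\end{proof}

\quasi*
\begin{proof}
By Lemma~\ref{lem:pad}, it suffices to treat $(k,r)=(2,4)$ and $(3,3)$. Use Theorem~\ref{thm:game}(i), followed by Lemma~\ref{lem:binary}(ii) for $p=2$ or by Lemma~\ref{lem:ternary} for $p=3$. In both cases the running time, and hence $N$, is at most $2^{O(s^8)}=2^{(\log n)^{8+o(1)}}$, while $\log\ell=(\log n)^{1-o(1)}$.
\end{proof}

\subsection{Hardness of promise conflict-free colouring}

It remains to transfer these results to CF colourings.

\begin{lemma}\label{lem:pairs}
Let $\mathbf{X}$ be a hypergraph whose edges are each written as a list of $a$ pairs of vertices. One can construct in polynomial time a $2a$-uniform hypergraph $\mathbf{X}'$ such that:
\begin{enumerate}
\item if some 2-colouring of $\mathbf{X}$ splits a pair of every edge, then $\mathbf{X}'$ has a CF $(a+1)$-colouring;
\item if $\mathbf{X}'$ has a CF $\ell$-colouring, then $\mathbf{X}$ has an NAE $\ell^a$-colouring.
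\end{enumerate}
\end{lemma}
\begin{proof}
The vertices of $\mathbf{X}'$ are $(x,j)$, for a vertex $x$ of $\mathbf{X}$ and $j\in[a]$. Each edge of $\mathbf{X}$ gives an edge of $\mathbf{X}'$ in which the $j$-th pair is placed in the $j$-th copy. For (i), let $\sigma$ be the given colouring by $\{0,1\}$, and colour $(x,j)$ by $j\cdot\sigma(x)$. If the $j$-th pair is split, then the colour $j$ occurs exactly once. For (ii), colour $x$ by the tuple of the colours of its copies. A monochromatic edge would give an edge of $\mathbf{X}'$ in which each pair is monochromatic, so that no colour is unique.
\end{proof}

\cf*
\begin{proof}
Let $\gamma<1$. By Theorem~\ref{thm:main}, 2-colourable hypergraphs of some uniformity $r_0$ are \NP-hard to colour with $2^{(\log N)^{\gamma'}}$ colours, for some $\gamma'>\gamma$. Write each edge $(x_1,\ldots,x_{r_0})$ as the list of pairs $(x_1,x_j)$ with $2\leq j\leq r_0$. Lemma~\ref{lem:pairs} then gives hardness for $k=r_0$ and $r=2r_0-2$. By Lemma~\ref{lem:pad}, this extends to all $k\geq r_0$ and $r\geq2r_0$.

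Now let $\gamma<1/8$; it suffices to treat $k=3$. For $r=3$, the CF and NAE colourings coincide, so Theorem~\ref{thm:quasi} applies. Lemma~\ref{lem:pad} extends this to all $r\geq5$. For $r=4$, apply Lemma~\ref{lem:pairs} with $a=2$ to the hypergraph that Lemma~\ref{lem:binary}(ii) produces in the proof of Theorem~\ref{thm:quasi}.

Each of these steps changes $\log N$ and $\log\ell$ by at most constant factors, which the slack in the exponent absorbs.
\end{proof}

\end{document}
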